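```latex
\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.08in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dd}{\,d}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}
\title[Endpoint regularity of $p$-harmonic functions]{Endpoint regularity of
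$p$-harmonic functions:\\ Jacobi supersolutions and the sharp exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u$ be a $p$-harmonic function on a domain of $\R^n$. Its optimal
regularity is known when $n=2$, by a theorem of Iwaniec and Manfredi. For every
$n\ge8$ we determine the limit of the optimal regularity as $p\downarrow1$: it
is $C^{1+\gamma_n}$, where $\gamma_n=\frac12(n-3-\sqrt{n^2-10n+17})\in(1,2]$.
Consequently, in every dimension, $p$-harmonic functions are of class $C^2$ once
$p$ is close to one, and entire solutions of at most quadratic growth are then
affine. The proof shows that along a blow-up sequence the level sets converge to
area-minimizing hypersurfaces, on which the reciprocal of the gradient becomes a
supersolution of the Jacobi operator. Homogeneous solutions modelled on Lawson
cones show that $\gamma_n$ cannot be increased.
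\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

For $1<p<\infty$ a function on a domain of $\R^n$ is $p$-harmonic if it is a weak
solution of $\diver(|\nabla u|^{p-2}\nabla u)=0$. Such a function is smooth away
from its critical points, and across them its gradient is H\"older continuous
with some exponent $\alpha(n,p)>0$
\cite{Uraltseva1968,DiBenedetto1983,Lewis1983,Tolksdorf1984}. In the plane,
Iwaniec--Manfredi \cite{IwaniecManfredi1989} found the optimal regularity by a
hodograph transformation. In particular, planar $p$-harmonic functions are $C^2$
for $1<p<2$, and they become arbitrarily smooth as $p\downarrow1$.

For $n\ge3$ the hodograph transformation does not linearize the equation, and
finding the optimal regularity is a long-standing open problem; see
\cite{AraujoRicarteTeixeira2012,BalciBehnDieningStorn2025}. Recent progress
concerns $p$ near two and large $p$. Lee--Lee \cite{LeeLee2026} computed the
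first-order behavior of the optimal exponent as $p\downarrow2$, and
\cite{SharpNear2} shows that the planar exponent is optimal in every dimension
for $p>2$ close to two. Ma--Wang--Zhu \cite{MaWangZhu2026} treat large $p$
through a rigidity theorem for entire solutions. For $p<2$ close to two,
Kauranen--Siltakoski \cite{KauranenSiltakoski2026} constructed homogeneous
solutions in dimensions $n\ge3$ for which $|\nabla u|^{(p-2)/2}\nabla u$ is not
$C^1$, in contrast with the plane.

At the endpoint $p=1$ the equation becomes geometric. Limits of $p$-harmonic
functions have least gradient \cite{Juutinen2005}, their fluxes converge to
calibrations \cite{MazonRossiSegura2014}, and their logarithms converge to weak
inverse mean curvature flows \cite{Moser2007,KotschwarNi2009}; Xu \cite{Xu2026}
describes the last limit in detail in the plane. These limits do not by
themselves give regularity for $p>1$. A function of least gradient may jump, and
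for $n\ge8$ its level sets may be singular \cite{BombieriDeGiorgiGiusti1969}.
A finer description is due to Park \cite{Park2026}. At a strictly stable minimal
boundary the capacitary potential forms a Gaussian layer, whose lapse $g$ solves
the reciprocal Jacobi equation $Jg=g^{-1}$.

In this paper we use that idea to study critical points. We ask how smooth an
arbitrary $p$-harmonic function is when $p$ is close to one, in the dimensions
where minimizing hypersurfaces have singularities. The answer is given by the
decay rate of positive Jacobi supersolutions on minimizing cones.

\subsection*{Setting and main results}
For $\beta>0$ we write $C^{1+\beta}=C^{m,\mu}$, where $1+\beta=m+\mu$ with $m$ an
integer and $0<\mu\le1$. The optimal exponent is
\[
 \beta^*(n,p)=\sup\bigl\{\beta:\ \text{every $p$-harmonic function on a domain
 of $\R^n$ is in }C^{1+\beta}_{\mathrm{loc}}\bigr\}.
\]
For $n\ge8$ let $\gamma_n$ be the smaller root of
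\begin{equation}\label{eq:gamma}
 \gamma\,(n-3-\gamma)=n-2,\qquad\text{that is,}\qquad
 \gamma_n=\frac{n-3-\sqrt{n^2-10n+17}}2 .
\end{equation}
Thus $\gamma_8=2$, $\gamma_9=3-\sqrt2$, and $1<\gamma_n\le2$ for all $n\ge8$.
Throughout, $\eps=p-1$.

\begin{maintheorem}[Endpoint regularity and Liouville theorem]\label{thm:A}
Let $n\ge8$ and $0<\beta<\gamma_n$. There is $p_0=p_0(n,\beta)>1$ such that the
following hold for $1<p<p_0$.
\begin{enumerate}
\item[\textup{(i)}] \textup{(Regularity.)} If $u$ is $p$-harmonic in
$B_2\subset\R^n$ and $|\nabla u|\le1$, then
$\|u-u(0)\|_{C^{1+\beta}(B_{1/2})}\le C(n,p,\beta)$. At the noncritical points
of $B_{1/2}$,
\begin{equation}\label{eq:pointwise}
 |D^ku|\le C(n,p,\beta,k)\,|\nabla u|^{1-(k-1)/\beta}\qquad(k\ge1).
\end{equation}
\item[\textup{(ii)}] \textup{(Liouville theorem.)} If $u$ is $p$-harmonic in
$\R^n$ and $u=O(|x|^{1+\beta})$ at infinity, then $u$ is affine.
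\end{enumerate}
\end{maintheorem}

Since $\gamma_n>1$, and since adding variables preserves $p$-harmonicity, we
obtain the following.

\begin{corollary}\label{cor:C2}
For every $n\ge2$ there is $p_0(n)>1$ such that, for $1<p<p_0(n)$, every
$p$-harmonic function on a domain of $\R^n$ is of class $C^2$, and every entire
$p$-harmonic function of at most quadratic growth is affine.
\end{corollary}

The threshold $\gamma_n$ is optimal in both parts of Theorem~\ref{thm:A}.

\begin{maintheorem}[Sharp endpoint exponent]\label{thm:B}
Let $n\ge8$ and $\beta>\gamma_n$. For all $p>1$ sufficiently close to one there
is an entire $p$-harmonic function, homogeneous of positive degree less than
$1+\beta$, which is not in $C^{1+\beta}$ near the origin. Hence
\[
 \lim_{p\downarrow1}\beta^*(n,p)=\gamma_n\qquad(n\ge8).
\]
\end{maintheorem}

\begin{remark}
The number $p_0$ comes from a compactness argument and is not effective. We do
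not decide whether $p$-harmonic functions are $C^2$ in the whole range $1<p<2$,
and no sharpness is claimed for $n\le7$.
\end{remark}

\subsection*{The lapse principle}
The lapse of the level sets of $u$ is $\ell=|\nabla u|^{-1}$. With
$\nu=\nabla u/|\nabla u|$, their mean curvature is $\eps\,\partial_\nu\log\ell$,
and differentiating it along the normal gives
\begin{equation}\label{eq:lapse-intro}
 J\ell=\eps\,\ell\;\partial_\nu\partial_\nu\log\ell,\qquad J=-\Delta-|\II|^2 .
\end{equation}
For a Gaussian profile this is the equation $Jg=g^{-1}$ of \cite{Park2026}, which
is found there by matching the energy with the dual bound of a divergence-free
field. We take two ideas from that paper: the comparison of the energy with a
flux field, and the fact that the limiting lapse is governed by $J$. Our leaves
are not given in advance, and they may be noncompact and singular. What survives
in this generality is the sign of $Jg$. The right side of \eqref{eq:lapse-intro}
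is nonnegative where $\ell$ is least along the normal, and we prove that the
lower limit $g$ of the lapses satisfies $Jg\ge0$ on every leaf
(Proposition~\ref{prop:lapse}). On a nonflat leaf such a function must decay at
the rate $\gamma_n$. This is incompatible with a gradient that grows more slowly
than $|x|^{\gamma_n}$.

Several other ingredients have precedents. The decay of Jacobi supersolutions
(Proposition~\ref{prop:decay}) is a variant of results of Simon \cite{Simon2008},
Wang \cite{Wang2024} and Chodosh--Mantoulidis--Schulze
\cite{ChodoshMantoulidisSchulze2024}. Estimates like Lemma~\ref{lem:layer} appear
in the study of traces of divergence-free fields
\cite{ChambolleGoldmanNovaga2015,LeonardiSaracco2022}. The proof of
Lemma~\ref{lem:degiorgi} combines a double integration by parts, in the spirit of
\cite{KochZhangZhou2019}, with an integral-geometric argument of Croke's type
\cite{Croke1984}. Deducing regularity near an endpoint from minimal surface
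theory is the strategy of Caffarelli--Valdinoci \cite{CaffarelliValdinoci2013}
for nonlocal minimal surfaces.

\subsection*{Organization}
Section~\ref{sec:prelim} constructs the leaves and their calibration.
Section~\ref{sec:local} shows that a flat leaf forces the fluxes to converge
uniformly to a constant, and deduces that the normals converge at regular points
of any leaf. Section~\ref{sec:lapse} proves the Jacobi inequality for the
limiting lapse and the decay of supersolutions. Theorem~\ref{thm:A} follows in
Section~\ref{sec:global} by a blow-up argument, and Theorem~\ref{thm:B} is proved
in Section~\ref{sec:sharp}. Appendix~\ref{app} contains two calculations.

\section{Preliminaries and primal--dual estimates}\label{sec:prelim}

Let $n\ge8$ and $0<\eps\le1$. For a $(1+\eps)$-harmonic function $u$ put
\[
 s=|\nabla u|,\qquad X=s^{\eps-1}\nabla u,\qquad \nu=\nabla u/s,\qquad
 P=I-\nu\otimes\nu,\qquad A=P+\eps\,\nu\otimes\nu,
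\]
the last three on $\{s>0\}$. The flux $X$ is continuous and divergence-free,
$|X|=s^\eps$, and $DX=s^{\eps-1}A\,D^2u$ on $\{s>0\}$. We write $x=(x',x_n)$ and
$\HH=\{x_n>0\}$. In Sections~\ref{sec:prelim}--\ref{sec:lapse} no constant depends
on $\eps$ unless this is stated.

\subsection{Results from the literature}
We use the following facts.
\begin{enumerate}
\item[(K1)] For fixed $p$, a $p$-harmonic function satisfies
$\|\nabla u\|_{C^\alpha(B_1)}\le C(n,p)\sup_{B_2}|u|$ for some
$\alpha=\alpha(n,p)>0$ \cite{DiBenedetto1983,Lewis1983,Tolksdorf1984}. By
Schauder theory, if $\Lambda^{-1}\le s\le\Lambda$ in $B_1$, then
$|D^ku(0)|\le C(n,p,k,\Lambda)$ for $k\ge1$.
\item[(K2)] If $v>0$ is $(1+\eps)$-harmonic in $B_r(z)$, then
$\eps|\nabla v|\le C_nv/r$ in $B_{r/2}(z)$ \cite[Theorem~1.1]{KotschwarNi2009}.
\item[(K3)] Perimeter-minimizing sets satisfy the standard compactness,
monotonicity and regularity theorems. A minimizing set in $\R^n$ with nonempty
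boundary which contains a half-space, or is contained in one, is a half-space
\cite[Chapter~17]{Giusti1984}. We write $\partial E=\spt|D\one_E|$, and $\reg$
denotes the regular part.
\item[(K4)] Let $\Sigma\ni0$ be the boundary of a minimizing set in $\R^n$, and
let $g>0$ be superharmonic on $\reg\Sigma$. Then
$r^{1-n}\int_{\Sigma\cap B_r}g\le C_n\inf_{\reg\Sigma\cap B_r}g$ for all $r>0$
\cite[Theorem~6]{BombieriGiusti1972}. (The proof given there for $C^1$ functions
applies to the truncations $\min\{g,k\}$, as the singular set has zero capacity.)
\item[(K5)] Let $\Gamma$ be the regular part of the link of a nonflat minimizing
hypercone in $\R^n$. The infimum of the first Dirichlet eigenvalue of
$-\Delta_\Gamma-|\II|^2$ over domains $\Omega\Subset\Gamma$ is at most $-(n-2)$
\cite{Simons1968,Zhu2018}. By stability it is at least $-(n-3)^2/4$.
\end{enumerate}

\subsection{Endpoint sequences and calibrated sets}
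An \emph{endpoint sequence} is a sequence of $(1+\eps_j)$-harmonic functions
$u_j$ on balls $B_{R_j}$ such that
\[
 \eps_j\to0,\qquad R_j\to\infty,\qquad \limsup_j\,\sup|X_j|\le1,\qquad
 X_j\rightharpoonup Y\ \text{ weakly$^*$ in }L^\infty_{\mathrm{loc}}(\R^n).
\]
Then $|Y|\le1$ and $\diver Y=0$. Multiplying $u_j$ by constants $c_j>0$ with
$c_j^{\eps_j}\to1$ changes neither the level sets nor the limiting behavior of
$X_j$. In the proofs of this section and the next we therefore assume
$|X_j|\le1$.

For $v\in BV_{\mathrm{loc}}$ and a compactly supported Lipschitz function
$\psi\ge0$, mollification of $v$ gives the dual bound
\begin{equation}\label{eq:dual}
 -\int v\,Y\cdot\nabla\psi\dd x\le\int\psi\dd|Dv| .
\end{equation}
We say that $Y$ \emph{calibrates} $E$ if equality holds for $v=\one_E$ and all
such $\psi$. A nonempty boundary of a calibrated set is a \emph{leaf}.

Calibrated sets minimize perimeter: take $\psi=1$ on the region where a
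competitor differs from $E$. By submodularity of the perimeter, unions and
intersections of two calibrated sets are calibrated. By lower semicontinuity, if
$Y_i$ calibrates $E_i$, $Y_i\rightharpoonup Y'$ and $E_i\to E'$ in
$L^1_{\mathrm{loc}}$, then $Y'$ calibrates $E'$.

\begin{lemma}\label{lem:parallel}
Suppose that $Y$ calibrates $\HH$ and $E$, and let $z\in\partial E$. If $z_n>0$,
then $Y$ calibrates $\{x_n>z_n\}$. If $z_n=0$, then $E=\HH$.
\end{lemma}

\begin{proof}
By (K3), $E\cap\HH$ is empty or equals $\{x_n>b\}$ with $b\ge0$, and $E\cup\HH$
is $\R^n$ or equals $\{x_n>a\}$ with $a\le0$. If $z_n>0$, then $b=z_n$. If
$z_n=0$, then either $a=b=0$, or $E$ agrees near $z$ with the complement of
$\HH$. The second case is impossible, because passing to the complement changes
the sign of the left side of \eqref{eq:dual}.
\end{proof}

\begin{lemma}[Rescaling]\label{lem:rescale}
Let $(u_j)$ be an endpoint sequence and let $I_i\subset(0,\infty)$ be compact
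intervals. If $j_i\to\infty$ fast enough, then for any $\lambda_i\in I_i$ a
subsequence of $\lambda_i^{-1}u_{j_i}(\lambda_i\,\cdot)$ is an endpoint sequence.
Its limit field is a weak$^*$ limit of $Y(\lambda_i\,\cdot)$.
\end{lemma}

\begin{proof}
The rescaled flux is $X_{j_i}(\lambda_i\,\cdot)$. For fixed $i$ and a fixed test
function, the dilates by $\lambda\in I_i$ form a compact subset of $L^1$. So
$X_j(\lambda\,\cdot)-Y(\lambda\,\cdot)\rightharpoonup0$ uniformly in
$\lambda\in I_i$, and a diagonal argument applies.
\end{proof}

\subsection{Construction of the leaves}
If $h>0$ and $v=\min\{(u-t)_+/h,1\}$, then
$X\cdot\nabla v=h^\eps|\nabla v|^{1+\eps}$. Hence, for cutoff functions
$\psi\ge0$,
\begin{equation}\label{eq:primal}
 h^\eps\int\psi\,|\nabla v|^{1+\eps}\dd x=-\int v\,X\cdot\nabla\psi\dd x .
\end{equation}

\begin{lemma}[Density of superlevel sets]\label{lem:density}
There is $c_0=c_0(n)>0$ such that, if $|X|\le1$ in $B_r(z)$ and
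$u(z)\ge t+4^{-1/\eps}r$, then $|\{u>t\}\cap B_r(z)|\ge c_0r^n$.
\end{lemma}

\begin{proof}
We may assume $B_r(z)=B_1$. Put
\[
 t_i=t+\tfrac12\,4^{-1/\eps}(1-2^{-i}),\qquad r_i=\tfrac12+2^{-i-1},\qquad
 m_i=|\{u>t_i\}\cap B_{r_i}| .
\]
Apply \eqref{eq:primal} at the level $t_i$ with $h=t_{i+1}-t_i$, so that
$h^\eps\ge2^{-i-4}$, and with a cutoff between $B_{r_{i+1}}$ and $B_{r_i}$. Since
$|\nabla v|\le|\nabla v|^{1+\eps}+\one_{\{v>0\}}$, the Sobolev inequality gives
\[
 m_{i+1}^{1-1/n}\le C\int|\nabla(\psi v)|\dd x\le C4^im_i .
\]
If $m_0$ is below a dimensional constant, then $m_i\to0$. This gives
$u\le t+\frac124^{-1/\eps}$ in $B_{1/2}$, contrary to the hypothesis.
\end{proof}

A point $y$ is \emph{saturated} if, along a subsequence, there are $y_j\to y$
with $|X_j(y_j)|\to1$. At such a point \eqref{eq:primal} matches the dual bound
\eqref{eq:dual} in the limit.

\begin{proposition}[Leaves through saturated points]\label{prop:leaf}
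Let $y_j\to y$ and $|X_j(y_j)|\to1$. Along a subsequence there are $t_j$ such
that $\{u_j>t_j\}$ converges in $L^1_{\mathrm{loc}}$ to a calibrated set $E$ with
$y\in\partial E$.
\end{proposition}

\begin{proof}
Let $m_j$ and $m_j+3h_j$ be the minimum and the maximum of $u_j$ on
$\overline B_{\eps_j}(y_j)$. By (K2) and $s_j\le1$ we have
$c\,\eps_j^2s_j(y_j)\le h_j\le\eps_j$, so $h_j^{\eps_j}\to1$. Put
$v_j=\min\{(u_j-m_j-h_j)_+/h_j,1\}$. By \eqref{eq:primal} and the inequality
$|\xi|\le|\xi|^{1+\eps}+\eps$,
\[
 \int\psi|\nabla v_j|\dd x\le-h_j^{-\eps_j}\int v_jX_j\cdot\nabla\psi\dd x
 +\eps_j\int\psi\dd x .
\]
Thus a subsequence of $v_j$ converges in $L^1_{\mathrm{loc}}$ and almost
everywhere to some $v\in BV_{\mathrm{loc}}$, for which \eqref{eq:dual} is an
equality. By the coarea formula, $E=\{v>t\}$ is calibrated for almost every
$t\in(0,1)$. Fix such a $t$ with $|\{v=t\}|=0$, and let $t_j=m_j+(1+t)h_j$.

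For fixed $r>0$ and large $j$ we have $h_j\ge4^{-1/\eps_j}r$. Apply
Lemma~\ref{lem:density} to $u_j$ at the maximum point and to $-u_j$ at the
minimum point. It follows that $\{v=1\}$ and $\{v=0\}$ each have measure at least
$c_0r^n$ in $B_r(y)$. Hence $y\in\partial E$.
\end{proof}

\section{Flat leaves and local analysis}\label{sec:local}

The Jacobi inequality will be proved by the maximum principle. This requires
pointwise convergence of the normals $\nu_j$, whereas so far $X_j$ converges only
weakly. The main step is the following.

\begin{proposition}[Flat leaves]\label{prop:flat}
If $Y$ calibrates a half-space with inner unit normal $e$, then $X_j\to e$
locally uniformly in $\R^n$.
\end{proposition}

\subsection{A De Giorgi inequality for the flux}
Suppose $|X|\le1$. For $0<\sigma\le\frac12$ let
$S_\sigma=\{\omega\in\mathbb S^{n-1}:\omega_n\ge\sigma\}$ and
\[
 D_\sigma=\bigl\{x:\ \partial_\omega u(x)<(1-\sigma)^{1/\eps}
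 \text{ for some }\omega\in S_\sigma\bigr\}.
\]
These sets are open and decrease with $\sigma$. Outside $D_\sigma$ we have
$|X|\ge1-\sigma$, and the angle between $\nu$ and $e_n$ is at most
$\arcsin\sigma$. Therefore
\begin{equation}\label{eq:outside}
 |X-e_n|\le3\sigma\qquad\text{outside }D_\sigma .
\end{equation}
Conversely, if $|X-e_n|\le\sigma/4$, then $|\nu-e_n|\le\sigma/2$, and so
$(\partial_\omega u)^\eps\ge(1-\sigma/4)(\sigma/2)^\eps$ for
$\omega\in S_\sigma$. Since $|X-e_n|^2\le2(1-X\cdot e_n)$, it follows that
\begin{equation}\label{eq:inside}
 \one_{D_\sigma}\le32\,\sigma^{-2}(1-X\cdot e_n)\qquad\text{for }\eps\le\eps(\sigma).
\end{equation}

\begin{lemma}\label{lem:degiorgi}
Let $0<\sigma<\sigma'\le\frac12$ and $\eta=\sigma'-\sigma$. Let
$\zeta\in C^2_c$ satisfy $0\le\zeta\le1$ and $\zeta=1$ on an open set $U$.
Suppose that $u$ is $(1+\eps)$-harmonic with $|X|\le1$ near $\spt\zeta$. Then
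\begin{equation}\label{eq:degiorgi}
 |D_{\sigma'}\cap U|^{1-1/n}\le C_n\eta^{-2n}\,|D_\sigma\cap\spt\zeta|^{1/2}
 \Bigl(\int_{D_\sigma}\bigl(|\nabla\zeta|^2+|D^2\zeta|\bigr)\dd x\Bigr)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Denote the last integral by $Z$. Let $F(t)$ equal $1$ for
$t_+^\eps\le1-\sigma'$ and $0$ for $t_+^\eps\ge1-\sigma$, and let it be affine in
$t^\eps$ in between. For $\omega\in S_\sigma$ put $u_\omega=\partial_\omega u$
and $f_\omega=F(u_\omega)$. Then $f_\omega=0$ outside $D_\sigma$.

\emph{The energy estimate.} The function $1-f_\omega$ is locally Lipschitz and is
supported in $\{s>0\}$, where $\diver\partial_\omega X=0$. Test this equation
with $(1-f_\omega)\zeta^2$, integrate by parts once more in the direction
$\omega$, and use $\int X\cdot\nabla\partial_\omega(\zeta^2)=0$. The result is
\begin{equation}\label{eq:caccioppoli}
 \int\zeta^2Q_\omega\dd x
 =-\int\partial_\omega f_\omega\;X\cdot\nabla(\zeta^2)\dd x
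 -\int f_\omega\,X\cdot\nabla\partial_\omega(\zeta^2)\dd x,
\end{equation}
where $Q_\omega=-\partial_\omega X\cdot\nabla f_\omega
=|F'(u_\omega)|\,s^{\eps-1}\langle A\nabla u_\omega,\nabla u_\omega\rangle$.
By the Cauchy--Schwarz inequality,
$|\partial_\omega f_\omega|^2\le Q_\omega M_\omega$ with
$M_\omega=|F'(u_\omega)|\,s^{1-\eps}\langle A^{-1}\omega,\omega\rangle$. Where
$M_\omega\ne0$ we have $\tau:=\nu\cdot\omega>0$ and
\[
 M_\omega\le\frac\eps\eta\,(s\tau)^{\eps-1}s^{1-\eps}\Bigl(1+\frac{\tau^2}\eps\Bigr)
 \le\frac{\eps\tau^{\eps-1}+1}\eta .
\]
Since $\int_0^1\eps\tau^{\eps-1}\dd\tau=1$, averaging over the directions gives a
bound independent of $\eps$:
\[
 \int_{S_\sigma}M_\omega\dd\omega\le C\eta^{-1}\one_{D_\sigma}.
\]
Integrate \eqref{eq:caccioppoli} over $S_\sigma$ and absorb the first term on the
right. This gives $\iint\zeta^2Q_\omega\le C\eta^{-1}Z$, and hence
\begin{equation}\label{eq:directional}
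 \int_{S_\sigma}\int|\partial_\omega(\zeta f_\omega)|\dd x\dd\omega
 \le C\eta^{-1}|D_\sigma\cap\spt\zeta|^{1/2}Z^{1/2}.
\end{equation}

\emph{The measure estimate.} Let $G=D_{\sigma'}\cap U$ and $x\in G$. Choose
$\omega_0\in S_{\sigma'}$ with $u_{\omega_0}(x)<(1-\sigma')^{1/\eps}$. Consider
the directions $\omega=\cos\vartheta\,\omega_0+\sin\vartheta\,\xi$, where
$0\le\vartheta\le\eta$ and $\xi\perp\omega_0$ is a unit vector with
$u_\xi(x)\le0$. They lie in $S_\sigma$, they satisfy $f_\omega(x)=1$, and they
form a set of measure at least $c\eta^{n-1}$.

Let $L(x,\omega)>0$ be the length of $G\cap(x+\R\omega)$. In polar coordinates,
\[
 \int_{\mathbb S^{n-1}}L(x,\omega)\dd\omega=2\int_G|x-y|^{1-n}\dd y\le C|G|^{1/n}.
\]
By the Cauchy--Schwarz inequality,
$c\eta^{2n-2}\le|G|^{1/n}\int_{S_\sigma}f_\omega(x)L(x,\omega)^{-1}\dd\omega$. On
each line parallel to $\omega$, the integral of $f_\omega/L$ over $G$ is at most
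$\sup\zeta f_\omega\le\int|\partial_\omega(\zeta f_\omega)|$. Integrating over
$x\in G$ and using \eqref{eq:directional} proves \eqref{eq:degiorgi}.
\end{proof}

We write $D^j_\sigma$ for the sets associated with $u_j$.

\begin{corollary}\label{cor:uniform}
If $Y=e_n$ almost everywhere in $B_r$, then $X_j\to e_n$ uniformly in $B_{r/2}$.
\end{corollary}

\begin{proof}
Fix $0<\sigma\le\frac14$. Put $\sigma_i=(2-2^{-i})\sigma$,
$r_i=(1+2^{-i})r/2$ and $m_i=|D^j_{\sigma_i}\cap B_{r_i}|$.
Lemma~\ref{lem:degiorgi} gives $m_{i+1}^{1-1/n}\le C^{i+1}m_i$ with
$C=C(n,\sigma,r)$. By \eqref{eq:inside}, $m_0\to0$ as $j\to\infty$. So for large
$j$ we have $m_i\to0$ as $i\to\infty$, and the open set
$D^j_{2\sigma}\cap B_{r/2}$ is empty. Now use \eqref{eq:outside}.
\end{proof}

\subsection{The layer at a flat leaf}
In a Gaussian layer the flux departs quadratically from its value on the leaf.
The same holds on average at any flat leaf, as one sees by testing with the
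collar of a lapse $v$.

\begin{lemma}[Quadratic layer]\label{lem:layer}
If $Y$ calibrates $\HH$, then for all $R,\tau>0$,
\[
 \int_{\{|x'|<R,\ |x_n|<\tau\}}(1-Y_n)\dd x\le C\tau^3R^{n-3}.
\]
In particular, the origin is saturated.
\end{lemma}

\begin{proof}
Put $Z=e_n-Y$, so that $|Z|^2\le2Z_n$. Let $v(x')=(2-|x'|/R)_+$,
$\psi=(\tau v-|x_n|)_+$ and $U=\{0<x_n<\tau v\}$. Both $Y$ and $e_n$ calibrate
$\HH$, so $\int_\HH Z\cdot\nabla\psi=0$. Therefore
\[
 \int_UZ_n=\tau\int_UZ\cdot\nabla v
 \le\tau\Bigl(2\int_UZ_n\Bigr)^{1/2}\Bigl(\tau\int_{\R^{n-1}}v|\nabla v|^2\Bigr)^{1/2},
\]
which gives $\int_UZ_n\le C\tau^3R^{n-3}$. The lower half-space is treated in the
same way, since $\diver Z=0$. Letting $\tau\downarrow0$ shows that
$\|Y\|_{L^\infty(B_r)}=1$ for every $r>0$, so the origin is saturated.
\end{proof}

\begin{lemma}[Slabs]\label{lem:slab}
If $Y$ calibrates $\{x_n>a\}$ and $\{x_n>b\}$, where $a<b$, then $Y=e_n$ almost
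everywhere in $S=\{a<x_n<b\}$.
\end{lemma}

\begin{proof}
Let $m_\sigma(R)=\limsup_j|D^j_\sigma\cap S\cap\{|x'|<R\}|$, and let
$0<\tau<R$. Apply Lemma~\ref{lem:degiorgi} with
$\zeta=\zeta_1(x')\zeta_2(x_n)$. Here $\zeta_1$ cuts off between $|x'|=R$ and
$|x'|=2R$, and $\zeta_2$ equals one on $[a,b]$ and is supported in
$[a-\tau,b+\tau]$. Then $|\nabla\zeta|^2+|D^2\zeta|$ is at most $CR^{-2}$ in $S$,
and at most $C\tau^{-2}$ in the two adjacent layers. By \eqref{eq:inside} and
Lemma~\ref{lem:layer}, the part of $D^j_\sigma\cap\spt\zeta$ in these layers has
measure at most $C_\sigma\tau^3R^{n-3}+o(1)$. Letting $j\to\infty$ and then
$\tau\downarrow0$, we obtain
\[
 m_{\sigma'}(R)^{1-1/n}\le C(\sigma,\sigma')\,R^{-1}m_\sigma(2R)
 \qquad(\sigma<\sigma').
\]
Thus, if $m_\sigma(R)=O(R^{n-k})$ as $R\to\infty$ for every $\sigma$, then the
same holds with $kn/(n-1)$ in place of $k$. It holds for $k=1$, and so, after
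finitely many steps, for some $k>n$. As $m_\sigma$ is nondecreasing, it vanishes
identically. The claim follows from \eqref{eq:outside}.
\end{proof}

The next lemma will supply the second leaf of a slab.

\begin{lemma}\label{lem:second}
There are $\alpha,r_0,C_1>0$, depending only on $n$, with the following property.
Let $W_r=\{x:\ x_n\ge\alpha|x|,\ r\le|x|\le2\}$. If $Y$ calibrates $\HH$, then
along a subsequence
\[
 \liminf_j\,\max_{W_r}|X_j|\ge e^{-C_1r}\qquad\text{for every }0<r<r_0 .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:layer}, Proposition~\ref{prop:leaf} and
Lemma~\ref{lem:parallel}, we may assume that $\{u_j>t_j\}\to\HH$ and that
$|X_j(y_j)|\to1$ for some $y_j\to0$. Suppose that $|X_j|\le k$ on $W_r$ along a
further subsequence, where $\frac12\le k<1$. Put $h_j=k^{1/\eps_j}$ and
$T_j=\max_{W_r}u_j$. The intrinsic diameter of $W_r$ is at most $10$, so
$u_j\ge T_j-10h_j$ on $W_r$.

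For large $j$ the set $\{u_j>t_j\}$ meets $W_r$, so $T_j>t_j$. Hence
$\{u_j>T_j\}\subset\{u_j>t_j\}\setminus W_r$ and
\[
 |\{u_j>T_j\}\cap B_2|\le C(\alpha+r^n)+o(1)<c_0,
\]
provided $\alpha$ and $r_0$ are small. By Lemma~\ref{lem:density},
$v_j=T_j+h_j-u_j$ is positive in $B_1$. Also $v_j(re_n)\le11h_j$. By (K2),
\[
 s_j(y_j)\le\frac C{\eps_j}\,v_j(y_j)\le\frac C{\eps_j}\,h_j\,e^{C_1r/\eps_j}.
\]
Raising this to the power $\eps_j$ and passing to the limit gives
$k\ge e^{-C_1r}$. This proves the lemma, once $r_0$ is so small that
$e^{-C_1r_0}>\frac12$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
We may assume that the half-space is $\HH$. If the claim fails, then along a
subsequence there are bounded points $x_j$ with $|X_j(x_j)-e_n|\ge\eta>0$. The
rescalings of Lemma~\ref{lem:rescale} preserve this inequality, at the rescaled
points, and the calibration of $\HH$. Taking $\lambda_i=i$, we may assume
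$x_j\to0$.

By Lemma~\ref{lem:second} we can choose $j_i$, as large as we please, and
$z_i\in W_{1/i}$ such that $|x_{j_i}|\le i^{-2}$ and $|X_{j_i}(z_i)|\to1$.
Rescale by $\lambda_i=|z_i|\in[1/i,2]$. The rescaled points $x_{j_i}/\lambda_i$
still tend to $0$, and the new sequence has a saturated point $z$ with
$z_n\ge\alpha$. By Proposition~\ref{prop:leaf} and Lemmas~\ref{lem:parallel}
and~\ref{lem:slab}, its limit field $Y'$ equals $e_n$ in $\{0<x_n<\alpha\}$.

Repeat this step on the lower side, that is, for $-u(x',-x_n)$. The resulting
field $Y''$ equals $e_n$ in $\{-\alpha<x_n<0\}$. It also equals $e_n$ in
$\{0<x_n<\alpha/2\}$, being a limit of $Y'(\lambda_i\,\cdot)$ with
$\lambda_i\le2$. Corollary~\ref{cor:uniform} now contradicts
$|X_j(x_j)-e_n|\ge\eta$.
\end{proof}

\subsection{Convergence of the normals}

\begin{proposition}\label{prop:normals}
Let $E$ be calibrated and let $y$ be a regular point of $\Sigma=\partial E$. Let
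$d$ be the signed distance to $\Sigma$, positive in $E$, and put $N=\nabla d$
near $y$.
\begin{enumerate}
\item[\textup{(i)}] If $x_j\to y$, then $X_j(x_j)\to N(y)$.
\item[\textup{(ii)}] There are a neighborhood $U$ of $y$ and a constant $C$ such
that, whenever $x_j\to z\in U$ and $|X_j(x_j)|\to1$ along a subsequence, then
along it $\limsup_j|X_j(x_j)-N(z)|\le C|d(z)|$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Given any subsequence, apply Lemma~\ref{lem:rescale} about $y$ with
$\lambda_i=1/i$ and $|x_{j_i}-y|\le i^{-2}$. The new limit field calibrates the
tangent half-space of $E$, and Proposition~\ref{prop:flat} applies.

(ii) Otherwise there are saturated points $z_k\to y$ for which the estimate fails
with $C=k$. By (i), $z_k\notin\Sigma$ for large $k$. Say $d(z_k)>0$; the other
case is the same, with unions in place of intersections. Intersecting the set
given by Proposition~\ref{prop:leaf} with $E$, we find calibrated sets
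$E_k\subset E$ with $z_k\in\partial E_k$.

A subsequence converges to a minimizing set $E'\subset E$ with
$y\in\partial E'$. The tangent cones of $E'$ at $y$ lie in a half-space, so $y$
is a regular point of $\partial E'$ by (K3). By the strong maximum principle,
$\partial E'=\Sigma$ near $y$. Hence, in a fixed neighborhood of $y$,
$\partial E_k$ is the normal graph over $\Sigma$ of a function $w_k\ge0$ that
tends smoothly to zero. Both hypersurfaces are minimal, so $w_k$ solves a linear
elliptic equation with uniformly controlled coefficients. The Harnack inequality
and the gradient estimate give $|\nabla w_k|\le Cw_k$ near $y$. Thus the inner
normal of $E_k$ at $z_k$ lies within $Cd(z_k)$ of $N(z_k)$. By (i), applied to
$E_k$, this normal is the limit of $X_j(x_j)$ whenever $x_j\to z_k$. For large
$k$ this is a contradiction.
\end{proof}

\section{The limiting lapse}\label{sec:lapse}

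Let $J=-\Delta_\Sigma-|\II|^2$ be the Jacobi operator of a leaf $\Sigma$. A lower
semicontinuous function $g:\reg\Sigma\to(0,\infty]$ is a \emph{Jacobi
supersolution} if $J\phi(y)\ge0$ whenever a smooth function $\phi$ touches $g$
from below at $y$. Such a function is superharmonic.

\subsection{The Jacobi inequality}
On $\{s>0\}$ put
\[
 f=\log s,\qquad \kappa=P\nabla f=D\nu\,\nu,\qquad K=D\nu\,P,\qquad
 \cL=\tr(A\,D^2\,\cdot\,).
\]
Thus $K$ is the second fundamental form of the level set and
$|D\nu|^2=|K|^2+|\kappa|^2$. In Appendix~\ref{app:identities} we verify the
identities
\begin{equation}\label{eq:identities}
 \cL f=|K|^2+|\kappa|^2-\eps|\nabla f|^2,\qquad
 \cL\nu=-\bigl(|K|^2+\eps|\kappa|^2\bigr)\nu-2\eps\,D\nu\,\nabla f .
\end{equation}
The first is a form of \eqref{eq:lapse-intro}.

\begin{proposition}[Jacobi inequality for the lapse]\label{prop:lapse}
Let $(u_j)$ be an endpoint sequence such that $s_j$ is locally uniformly bounded,
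and put
\[
 g(x)=\liminf_{j\to\infty,\ x'\to x}\frac1{s_j(x')} .
\]
Then $g$ is a Jacobi supersolution on the regular part of every leaf.
\end{proposition}

\begin{proof}
Let $e^{-\varphi}$ touch $g$ from below at $y\in\reg\Sigma$. We must show that
\begin{equation}\label{eq:goal}
 \Delta_\Sigma\varphi\ge|\nabla\varphi|^2+|\II|^2\qquad\text{at }y .
\end{equation}
After adding $|x-y|^4$ to $\varphi$, the contact is strict. Extend $\varphi$ to
be constant along the normals of $\Sigma$. Let $d$, $N$ and $U$ be as in
Proposition~\ref{prop:normals}, and let $\overline B\subset U$ be a small closed
ball about $y$. Fix $\Lambda>0$. For $L\ge1$ consider
\[
 \Psi_{j,L}=f_j+\tfrac\Lambda2|\nu_j-N|^2-\varphi-Ld^2\qquad\text{on }\overline B,
\]
with the value $-\infty$ at critical points of $u_j$.

\emph{Choice of the points.} Let $F$ be the upper relaxed limit of
$f_j+\frac\Lambda2|\nu_j-N|^2$. It is upper semicontinuous and bounded above. By
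Proposition~\ref{prop:normals}(i), $F=-\log g$ on $\Sigma$. So $F-\varphi$ has on
$\Sigma\cap\overline B$ the strict maximum $0$ at $y$. It follows that any
maximum points $y_L$ of $F-\varphi-Ld^2$ satisfy $y_L\to y$ and
$Ld(y_L)^2\to0$ as $L\to\infty$.

For fixed $L$, along a subsequence, the maxima of $\Psi_{j,L}$ converge to
$\max(F-\varphi-Ld^2)\ge0$, and maximum points converge to such a point $y_L$. At
these points $f_j$ is bounded, so $|X_j|\to1$. By
Proposition~\ref{prop:normals}(ii), $\limsup_j|\nu_j-N|\le C|d(y_L)|$ there.
Choose $j=j(L)$ large and drop the index $j$. We obtain interior maximum points
$x_L\to y$ of $\Psi_{j(L),L}$ at which, with $\theta=\nu-N$,
\begin{equation}\label{eq:small}
 L\bigl(d^2+|\theta|^2\bigr)\to0,\qquad L^2\eps\to0 .
\end{equation}
Below, everything is evaluated at $x_L$, and $o(1)$ refers to $L\to\infty$.

\emph{The first-order condition.} We have
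$\nabla f=\nabla\varphi+2Ld\,N-\Lambda(D\theta)^T\theta$. Since
$|PN|\le|\theta|$, projecting by $P$ and using \eqref{eq:small} gives
$|\kappa-\nabla\varphi|\le o(1)(1+|K|+|\kappa|)$. Hence
\[
 |\kappa-\nabla\varphi|\le o(1)(1+|K|),\qquad |D\nu|\le C(1+|K|),\qquad
 |\nabla f|\le C(L+|K|).
\]
In particular $\eps|\nabla f|^2\le o(1)(1+|K|^2)$. By \eqref{eq:identities},
$|\cL\nu|\le C(1+|K|^2)$.

\emph{The second-order condition.} Using \eqref{eq:identities} again, and
$DN\,P\to\II(y)$, we find
\begin{align*}
 \cL f&\ge|K|^2+|\nabla\varphi|^2-o(1)(1+|K|^2),\\
 \cL\bigl(\tfrac12|\theta|^2\bigr)&\ge|D\theta\,P|^2+\theta\cdot(\cL\nu-\cL N)
 \ge|K-\II(y)|^2-o(1)(1+|K|^2).
\end{align*}
Since $\Sigma$ is minimal and $D^2d\,N=0$, we have
$|\cL d|\le C(|d|+|\theta|^2)$. Also $\langle AN,N\rangle\le|\theta|^2+\eps$. So
\eqref{eq:small} gives
\[
 \cL(Ld^2)=2L\langle AN,N\rangle+2Ld\,\cL d\to0,\qquad
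 \cL\varphi\to\Delta_\Sigma\varphi(y).
\]
The inequality $\cL\Psi_{j(L),L}\le0$ at $x_L$ now reads
\[
 \Delta_\Sigma\varphi(y)\ge|\nabla\varphi(y)|^2+|K|^2+\Lambda|K-\II(y)|^2
 -o(1)(1+|K|^2).
\]
Thus $K$ is bounded. Since
$|K|^2+\Lambda|K-\II|^2\ge\frac\Lambda{1+\Lambda}|\II|^2$, letting $L\to\infty$
and then $\Lambda\to\infty$ proves \eqref{eq:goal}.
\end{proof}

\subsection{Decay of supersolutions}

\begin{proposition}\label{prop:decay}
Let $\Sigma$ be the boundary of a minimizing set in $\R^n$, and let $g$ be a
Jacobi supersolution on $\reg\Sigma$ that is finite at some point. If
$g\ge c(1+|x|)^{-\beta}$ with $c>0$ and $0<\beta<\gamma_n$, then $\Sigma$ is a
hyperplane.
\end{proposition}

\begin{proof}
We may assume that $0\in\reg\Sigma$ and $g(0)<\infty$. Fix
$\beta<\beta_1<\beta_2<\gamma_n$ and put $m(R)=\inf_{\reg\Sigma\cap B_R}g$. The
function $R^{\beta_1}m(R)$ is bounded on bounded intervals and tends to infinity.
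So there are $R_i\to\infty$ such that
$R^{\beta_1}m(R)\le2R_i^{\beta_1}m(R_i)$ for all $R\le R_i$. On
$\Sigma_i=R_i^{-1}\Sigma$ the supersolutions $g_i=g(R_i\,\cdot)/m(R_i)$ satisfy
\begin{equation}\label{eq:gi}
 g_i\ge1\ \text{ in }B_1,\qquad
 \inf_{\reg\Sigma_i\cap B_\tau}g_i\le2\tau^{-\beta_1}\quad(0<\tau\le1).
\end{equation}

Suppose that $\Sigma$ is not a hyperplane. By the monotonicity formula, a
subsequence of $\Sigma_i$ converges to a nonflat minimizing cone $\mathbf C$,
smoothly on $\reg\mathbf C$. The lower relaxed limit $g_\infty\ge1$ of $g_i$ is a
Jacobi supersolution on $\reg\mathbf C\cap B_1$.

By \eqref{eq:gamma}, $\beta_2(n-3-\beta_2)<n-2$. So (K5) provides a connected
smooth domain $\Omega\Subset\Gamma$ in the link whose first eigenvalue $\mu$
satisfies
\[
 -\frac{(n-3)^2}4\le\mu<-\beta_2(n-3-\beta_2).
\]
Let $\phi$ be the first eigenfunction, with $0<\phi\le1$ in $\Omega$. On the cone
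over $\Omega$ we have $J(r^{-b}\phi)=(b(n-3-b)+\mu)\,r^{-b-2}\phi$ for every $b$.
Take $b=(n-3)/2>\beta_2$ and $0<\tau<\frac18$. Then
\[
 \psi=\bigl(r^{-\beta_2}-\tau^{\,b-\beta_2}r^{-b}\bigr)\phi
\]
satisfies $J\psi<0$ for $\tau<r<\frac12$. It vanishes at $r=\tau$ and over
$\partial\Omega$, and it is at most $2^{\beta_2}$ at $r=\frac12$. No positive
multiple of $\psi$ can touch $g_\infty$ from below at an interior point, so
$g_\infty\ge2^{-\beta_2}\psi$.

Fix a nonempty open set $\Omega'\Subset\Omega$. Then
$g_\infty\ge c\tau^{-\beta_2}$ on the part of the cone over $\Omega'$ with
$2\tau\le r\le3\tau$, where $c>0$ does not depend on $\tau$. Hence, for large
$i$, we have $g_i\ge\frac c2\tau^{-\beta_2}$ on a subset of
$\Sigma_i\cap B_{4\tau}$ of area at least $c'\tau^{n-1}$. By (K4) and
\eqref{eq:gi}, $\tau^{-\beta_2}\le C\tau^{-\beta_1}$ with $C$ independent of
$\tau$. This is false for small $\tau$.
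\end{proof}

\section{Globalization and proof of Theorem~\ref{thm:A}}\label{sec:global}

Call a ball \emph{good} if $X$ has no zero in it and
$|X(y)-X(z)|\le\frac14|X(y)|$ for all its points $y,z$. For $x\in B_1$ let
$\delta(x)=1-|x|$, and let $r(x)$ be the supremum of the radii
$\rho\le\delta(x)$ for which $B_\rho(x)$ is good, or $0$ if there is none. A ball
contained in a good ball is good, so $r$ is $1$-Lipschitz. It is positive exactly
where $s>0$.

\subsection{The regularity scale}

\begin{proposition}\label{prop:scale}
Let $0<\beta<\gamma_n$. There are $\eps_0,C>0$, depending on $n$ and $\beta$,
such that if $\eps\le\eps_0$ and $u$ is $(1+\eps)$-harmonic in $B_2$ with
$s\le1$, then
\[
 s(x)\le C\bigl(r(x)/\delta(x)\bigr)^\beta\qquad(x\in B_1).
\]
\end{proposition}

\begin{proof}
Put $Q=s\,(\delta/r)^\beta$ on $\{s>0\}\cap B_1$. If the claim fails, there are
$\eps_j\to0$, solutions $u_j$ and points $z_j$ with $Q_j(z_j)\to\infty$. Let
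$x_j$ maximize $Q_j$ over $\{x\in B_1:s_j(x)\ge s_j(z_j)\}$. The maximum exists:
$Q_j$ is continuous on this set, and near $\partial B_1$ uniform continuity of
$X_j$ gives $r_j=\delta$ and $Q_j\le1$ there. Put $\rho_j=r_j(x_j)$. Since
$s_j\le1$, we have $\delta(x_j)/\rho_j\to\infty$.

Let $x=x_j+\rho_jy$ with $|y|\le\delta(x_j)/(2\rho_j)$. Either
$s_j(x)\le s_j(x_j)$, or $x$ competes with $x_j$. In the second case
$\delta(x)\ge\delta(x_j)/2$ and $r_j(x)\le\rho_j(1+|y|)$. In both cases
$s_j(x)\le2^\beta(1+|y|)^\beta s_j(x_j)$. Replace $u_j$ by
$u_j(x_j+\rho_j\,\cdot)/(\rho_js_j(x_j))$, restricted to the ball of radius
$R_j=\min\{1/\eps_j,\delta(x_j)/(2\rho_j)\}$. Then
\begin{equation}\label{eq:blowup}
 s_j(0)=1,\qquad s_j(y)\le2^\beta(1+|y|)^\beta,\qquad
 B_1\text{ is good},\qquad B_2\text{ is not good}.
\end{equation}
Since $|X_j|\le(2+2R_j)^{\beta\eps_j}\to1$, a subsequence is an endpoint
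sequence. We may assume $\nu_j(0)\to e$.

By Proposition~\ref{prop:leaf}, superlevel sets of $u_j$ converge to a calibrated
set $E$ with $0\in\Sigma=\partial E$. As $B_1$ is good, for large $j$ the
function $u_j$ increases in $B_1$ along every direction within angle $\pi/4$ of
$e$. So $\Sigma$ is a Lipschitz minimal graph near $0$, and $0\in\reg\Sigma$.

By Proposition~\ref{prop:lapse} and \eqref{eq:blowup}, the limiting lapse $g$ is
a Jacobi supersolution on $\reg\Sigma$ with $g(0)\le1$ and
$g\ge2^{-\beta}(1+|y|)^{-\beta}$. By Proposition~\ref{prop:decay}, $E$ is a
half-space. By Proposition~\ref{prop:flat}, $X_j$ converges uniformly on $B_2$ to
a constant unit vector. Then $B_2$ is good for large $j$, contrary to
\eqref{eq:blowup}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
Now $p$ is fixed and the constants may depend on it. In a good ball $B_\rho(x)$
we have $(3/4)^{1/\eps}\le s/s(x)\le(5/4)^{1/\eps}$. So (K1) gives
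\begin{equation}\label{eq:schauder}
 |D^ku(x)|\le C_k\,s(x)\,\rho^{1-k}\qquad(k\ge1).
\end{equation}

(i) Put $\varrho=s^{1/\beta}$. By Proposition~\ref{prop:scale}, $r\ge c\varrho$
in $B_{1/2}$. Hence $|D^ku|\le C_k\varr}^{\,}\varrho^{1+\beta-k}$ where $s>0$, which is
\eqref{eq:pointwise}. The case $k=2$ gives $|\nabla\varrho|\le C$ where
$\varrho>0$. Since $\varrho$ is continuous, it is Lipschitz in $B_{1/2}$.

Write $1+\beta=m+\mu$ with $0<\mu\le1$. For $1\le k\le m$, extend $D^ku$ by zero
to the critical set. At a critical point $z$ we have
$|D^ku(x)|\le C|x-z|^{1+\beta-k}$. So $D^ku$ is continuous at $z$, and for $k<m$
it is differentiable there with zero derivative. Thus $u\in C^m(B_{1/2})$.

Let $x,y\in B_{1/2}$ with $\varrho(x)\ge\varrho(y)$. If
$|x-y|\le c\varrho(x)$ with $c$ small, then $\varrho\ge\varrho(x)/2$ on the
segment from $x$ to $y$, and
\[
 |D^mu(x)-D^mu(y)|\le C\varrho(x)^{\mu-1}|x-y|\le C|x-y|^\mu .
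\]
Otherwise $|D^mu(x)|+|D^mu(y)|\le C\varrho(x)^\mu\le C|x-y|^\mu$. This proves (i).

(ii) Choose $\beta<\beta'<\gamma_n$, and take $p_0-1\le\eps_0(n,\beta')$. By
(K1), $M_R=\sup_{B_{2R}}s\le CR^\beta$ for $R\ge1$. Let $s(x)>0$ and let
$R\ge2|x|$ be large. Apply Proposition~\ref{prop:scale}, with exponent $\beta'$,
to $u(R\,\cdot)/(RM_R)$. It shows that the ball about $x$ of radius
\[
 cR\bigl(s(x)/M_R\bigr)^{1/\beta'}\ge c\,s(x)^{1/\beta'}R^{1-\beta/\beta'}
\]
is good. Letting $R\to\infty$ in \eqref{eq:schauder} gives $D^2u(x)=0$. So the
continuous function $\nabla u$ is locally constant where it does not vanish, and
therefore it is constant. \qed

\section{Lawson cones and proof of Theorem~\ref{thm:B}}\label{sec:sharp}

Write $\R^n=\R^a\times\R^b$ with $|a-b|\le1$, so that $a,b\ge4$. Let the two
components of a point have lengths $r\cos\vartheta$ and $r\sin\vartheta$, and put
\[
 h(\vartheta)=(b-1)\cot\vartheta-(a-1)\tan\vartheta .
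\]
The function $h$ is decreasing, and its zero $\vartheta_0$ defines the Lawson
cone \cite{Lawson1972}. For $\lambda>0$ we look for a solution
$u=r^\lambda\phi(\vartheta)$ in the form $\lambda\phi=\varrho\cos\chi$,
$\phi'=-\varrho\sin\chi$ with $\varrho>0$. Then
$\nabla u=r^{\lambda-1}\varrho\,(\cos\chi\,e_r-\sin\chi\,e_\vartheta)$. The
compatibility of the two formulas, and the equation $\diver X=0$, read
\[
 \frac{\varrho'}\varrho\cos\chi=(\chi'-\lambda)\sin\chi,\qquad
 \bigl(n-1+\eps(\lambda-1)-\chi'\bigr)\cos\chi
 =\Bigl(\eps\frac{\varrho'}\varrho+h\Bigr)\sin\chi .
\]
Solving this linear system for $\chi'$ and $\varrho'/\varrho$ gives
\begin{align}
 \chi'&=\frac{(n-1+\eps(\lambda-1))\cos^2\chi+\eps\lambda\sin^2\chi-h\sin\chi\cos\chi}
 {\cos^2\chi+\eps\sin^2\chi},\label{eq:chi}\\
 \frac{\varrho'}\varrho&=\sin\chi\;
 \frac{(n-2-(1-\eps)(\lambda-1))\cos\chi-h\sin\chi}{\cos^2\chi+\eps\sin^2\chi}.
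 \label{eq:rho}
\end{align}

After multiplication by $\vartheta$, equation \eqref{eq:chi} has a saddle at
$(\vartheta,\chi)=(0,0)$ with eigenvalues $1$ and $-(b-1)$. Its unstable manifold
is a smooth solution $\chi_-$ with
\[
 \chi_-(0)=0,\qquad \chi_-'(0)=\frac{n-1+\eps(\lambda-1)}b .
\]
This solution extends to $[0,\pi/2)$ and depends continuously on $\lambda\ge0$.
The substitution $(\vartheta,\chi,a,b)\mapsto(\pi/2-\vartheta,\pi-\chi,b,a)$
preserves \eqref{eq:chi}. It gives in the same way a solution $\chi_+$ on
$(0,\pi/2]$ with $\chi_+(\pi/2)=\pi$. The following lemma is proved in
Appendix~\ref{app:shooting}.

\begin{lemma}[Shooting]\label{lem:shooting}
Let $\gamma_n<\beta_0<(n-3)/2$ and $\lambda=1+\beta_0$. For all small $\eps>0$,
\[
 \chi_-(\vartheta_0)\ge\pi/2\ge\chi_+(\vartheta_0).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Choose $\beta_0$ with $\gamma_n<\beta_0<\min\{\beta,3,(n-3)/2\}$. For $\lambda=0$
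the constant $\pi/2$ solves \eqref{eq:chi}, so in that case
$\chi_-(\vartheta_0)<\pi/2<\chi_+(\vartheta_0)$. By Lemma~\ref{lem:shooting} and
continuity, for each small $\eps$ there is $\lambda\in(0,1+\beta_0]$ for which
$\chi_-=\chi_+$.

For this solution the right side of \eqref{eq:rho} is bounded on $(0,\pi/2)$, so
$\varrho$ is bounded above and below. We obtain a function $u=r^\lambda\phi$ with
$|\nabla u|$ comparable to $r^{\lambda-1}$, which solves the equation away from
$\R^a\times\{0\}$ and $\{0\}\times\R^b$. These subspaces have codimension at
least four, $u\in W^{1,p}_{\mathrm{loc}}$, and $|X|\le Cr^{\eps(\lambda-1)}$ with
$\eps(\lambda-1)>-1$. A cutoff argument therefore shows that $u$ is $p$-harmonic
in $\R^n$.

Suppose that $u\in C^{1+\beta}$ near the origin. Since $\lambda<1+\beta$,
Taylor's formula and homogeneity show that $u$ is a polynomial. It is even and
$0<\lambda<4$, so it is quadratic. For $p$ close to one this contradicts
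Corollary~\ref{cor:C2}. Hence $\limsup_{p\downarrow1}\beta^*(n,p)\le\gamma_n$.
The reverse inequality for the lower limit is Theorem~\ref{thm:A}(i).
\end{proof}

\appendix
\section{Calculations}\label{app}

\subsection{The identities \eqref{eq:identities}}\label{app:identities}
On $\{s>0\}$ the equation is $\cL u=\Delta u-(1-\eps)D^2u(\nu,\nu)=0$. We have
$\partial_k\nu=s^{-1}P\nabla u_k$ and $D^2u\,\nu=s\nabla f$. Differentiating the
equation therefore gives $\cL u_k=2(1-\eps)\,\kappa\cdot\nabla u_k$. Substituting
$\nabla u=e^f\nu$, we obtain
\[
 \bigl(\cL f+\langle A\nabla f,\nabla f\rangle\bigr)\nu+2D\nu\,A\nabla f+\cL\nu
 =2(1-\eps)\bigl(|\kappa|^2\nu+D\nu\,\kappa\bigr).
\]
Here $A\nabla f=(1-\eps)\kappa+\eps\nabla f$, and $D\nu$ takes values in
$\nu^\perp$. The tangential part of the display gives
$P\cL\nu=-2\eps D\nu\,\nabla f$. Since $|\nu|=1$, we have
$\nu\cdot\cL\nu=-|K|^2-\eps|\kappa|^2$, and the second identity follows. The
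normal part reads
\[
 \cL f+(1-\eps)|\kappa|^2+\eps|\nabla f|^2-|K|^2-\eps|\kappa|^2=2(1-\eps)|\kappa|^2,
\]
which is the first identity.

\subsection{Proof of Lemma~\ref{lem:shooting}}\label{app:shooting}
By symmetry it suffices to treat $\chi=\chi_-$. Suppose that
$\chi(\vartheta_0)<\pi/2$. Since $\chi'>0$ wherever $\chi=0$ or $\chi=\pi/2$, we
have $0<\chi<\pi/2$ on $(0,\vartheta_0]$. Put
\[
 z=h\tan\chi,\qquad c_*=\frac{n-1}2,\qquad c=n-2-\beta_0>c_* .
\]
Then $z(\vartheta_0)=0$ and $z(0^+)=(b-1)\chi'(0)>c_*$. With
$\mu=h^2/(h^2+\eps z^2)$, equation \eqref{eq:chi} becomes
\begin{equation}\label{eq:z}
 hz'=(h^2+z^2)\chi'-z|h'|,\qquad
 \chi'=\mu\,(n-1+\eps\beta_0-z)+(1-\mu)(1+\beta_0).
\end{equation}
We compare this with its value for $\eps=0$, namely
\[
 G(\vartheta,z)=(h^2+z^2)(n-1-z)-z|h'| .
\]

\emph{Two lower bounds for $G$.} With $a'=a-1$ and $b'=b-1$, the
arithmetic--geometric mean inequality gives
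\begin{align*}
 h^2-|h'|&=b'(b'-1)\cot^2\vartheta+a'(a'-1)\tan^2\vartheta-2a'b'-(n-2)\\
 &\ge-2\max\{a',b'\}-(n-2).
\end{align*}
The last number is $-12$ for $n=8$, and it is at least $-(2n-3)$ for $n\ge9$. In
both cases it exceeds $-c_*^2$. Hence
$G(\vartheta,c_*)=c_*(h^2+c_*^2-|h'|)$ has a positive lower bound independent of
$\vartheta$.

Next, $|h'(\vartheta_0)|=2(n-2)$, so
$G(\vartheta_0,z)=z\,\bigl(z(n-1-z)-2(n-2)\bigr)$. By \eqref{eq:gamma} the
quadratic factor has the roots $1+\gamma_n<c_*$ and $n-2-\gamma_n>c$. So there
are $\eta>0$ and $\vartheta_1<\vartheta_0$, independent of $\eps$, such that
\[
 G\ge2\eta\qquad\text{on }\bigl((0,\vartheta_0]\times\{c_*\}\bigr)\cup
 \bigl([\vartheta_1,\vartheta_0]\times[c_*,c]\bigr).
\]

\emph{Conclusion.} Since $1/h$ is not integrable at $\vartheta_0$, we can choose
$\vartheta_2\in(\vartheta_1,\vartheta_0)$ with
$\eta\int_{\vartheta_1}^{\vartheta_2}h^{-1}\dd\vartheta>c$. For
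$\vartheta\le\vartheta_2$ and $z\le c$ we have $(h^2+z^2)(1-\mu)\le C\eps$. So,
for small $\eps$, \eqref{eq:z} gives $hz'\ge G-\eta$ there. It follows that
$z>c_*$ on $(0,\vartheta_2]$, and then that $z\ge c$ at some point of
$[\vartheta_1,\vartheta_2]$.

At any point of $[\vartheta_1,\vartheta_0)$ where $z=c$, the identity
$n-1-c=1+\beta_0$ and \eqref{eq:z} give $\chi'\ge n-1-c$. Hence $hz'\ge G>0$
there. So $z$ remains at least $c$ up to $\vartheta_0$, which contradicts
$z(\vartheta_0)=0$. \qed

\end{document}
```

Typographical correction: in Section 5.2(i), the second sentence after "Put $\varrho=s^{1/\beta}$" should begin `Hence $|D^ku|\le C_k\,\varrho^{1+\beta-k}$ where $s>0$`.
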